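# The exact localization threshold of the almost Mathieu and extended Harper operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency and every phase, we determine the coupling at which the almost Mathieu operator passes from singular continuous spectrum to Anderson localization. The threshold is the growth rate of an explicit product of small denominators. It can exceed the sum β+δ of the frequency and phase resonance exponents, so the localization half of Jitomirskaya's transition conjecture is false. We also determine the threshold for the extended Harper model, for all but countably many phases, with frequency resonances, phase resonances and anti-resonances all present. This disproves and corrects a conjecture of Han, Jitomirskaya and Yang.

## 1. Introduction

Let $\alpha$ be irrational, $\mathbb T=\mathbb R/\mathbb Z$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. The supercritical almost Mathieu operator is
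$$(H_{\lambda,\alpha,\theta}u)(n)=u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\alpha)\,u(n),\qquad \lambda>1 .$$
*Localization* means pure point spectrum with exponentially decaying eigenfunctions. It is obstructed by frequency resonances [Go] and phase resonances [JS], whose strengths are
$$\beta=\limsup_{|k|\to\infty}\frac{-\ln\|k\alpha\|}{|k|},\qquad \delta=\limsup_{|k|\to\infty}\frac{-\ln\|2\theta+k\alpha\|}{|k|}.$$

### Previous results

Jitomirskaya [J2] proved localization for Diophantine parameters. Her transition conjecture [J1], as formulated in [L2], places the transition at $\ln\lambda=\beta+\delta$. The threshold for $\ln\lambda$ was known in the following cases.

- It is $\beta$ if $\delta=0$ (Avila–You–Zhou [AYZ] for almost every phase, Jitomirskaya–Liu [JL1]).
- It is $\delta$ if $\beta=0$ (Jitomirskaya–Liu [JL2]).
- It is $2\beta$ if $2\theta\in\alpha\mathbb Z+\mathbb Z$ (Liu [L1, L3]).
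- It is $\max(\beta,\delta)$ for certain specially constructed pairs $(\alpha,\theta)$ (Liu [L2], He–Wang [HW]).

The last item disproves the singular continuous half of the conjecture. For general $(\alpha,\theta)$ the spectrum was known to be singular continuous when $\ln\lambda<\max(\beta,\delta)$, but the threshold was unknown.

### New results

Define
$$\Delta(\alpha,\theta)=\max_{s=\pm1}\ \limsup_{n\to\infty}\ -\frac1n\sum_{k=1}^n\ln\big|2\cos2\pi\theta-2\cos2\pi(s\theta+k\alpha)\big| .$$
If $2\theta\in\alpha\mathbb Z+\mathbb Z$, one difference may vanish, and that term is omitted.

**Theorem 1.** *Let $\alpha$ be any irrational number and $\theta$ any phase.*

1. *If $\ln\lambda>\Delta(\alpha,\theta)$, then $H_{\lambda,\alpha,\theta}$ has localization.*
2. *If $0<\ln\lambda<\Delta(\alpha,\theta)$, then its spectrum is purely singular continuous.*

*In case 1, if $2\theta\notin\alpha\mathbb Z+\mathbb Z$, every eigenfunction satisfies*
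$$\limsup_{|n|\to\infty}\frac{\ln|\phi(n)|}{|n|}=-(\ln\lambda-\Delta).$$

For the countably many phases with $2\theta\in\alpha\mathbb Z+\mathbb Z$ we have $\Delta=2\beta$, and we quote Liu's theorems. All other phases are treated here.

**Theorem 2.** *For all $\alpha$ and $\theta$,*
$$\max(\beta,\delta)\le\Delta\le\Delta^*(\beta,\delta):=\max\{\beta+\delta/2,\ \delta+\min(\delta,2\beta)\}.$$
*For every $\alpha$ with $0<\beta<\infty$ and every $\delta\in(0,\infty)$, there is a phase with exponent $\delta$ for which $\Delta=\Delta^*(\beta,\delta)$.*

So the conjectured localization for $\ln\lambda>\beta+\delta$ is **true when $\delta\le\beta$, and fails for suitable phases whenever $0<\beta<\delta<\infty$**. The failure occurs because a strong phase resonance can force a chain of weaker resonances, which assist tunnelling to it. If $0<\delta<\beta<\infty$, the threshold is always strictly below $\beta+\delta$.

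The extended Harper model is
$$(Hu)(n)=c(\theta+n\alpha)u(n+1)+\overline{c(\theta+(n-1)\alpha)}\,u(n-1)+v(\theta+n\alpha)u(n),\tag{1}$$
with
$$v(x)=2\cos2\pi x,\qquad c(x)=\lambda_1e^{-2\pi i(x+\alpha/2)}+\lambda_2+\lambda_3e^{2\pi i(x+\alpha/2)}.\tag{2}$$
We work in the region of positive Lyapunov exponent: $\lambda_j\ge0$ and $0<\max(\lambda_1+\lambda_3,\lambda_2)<1$. Put
$$a=|c|,\qquad \bar a=\exp\int_{\mathbb T}\ln a,\qquad \kappa=\tfrac12\big(1+\sqrt{1-4\lambda_1\lambda_3}\big),\qquad L=\ln(\kappa/\bar a).$$
Call $\theta$ *admissible* if $2\theta\notin\alpha\mathbb Z+\mathbb Z$ and $a(\theta+n\alpha)\ne0$ for all $n$. This excludes countably many phases. Set
$$V(x)=2\cos2\pi\theta-2\cos2\pi x=4\sin\pi(x-\theta)\sin\pi(x+\theta),$$
$$\Delta_c(\alpha,\theta)=\max_{s=\pm1}\ \limsup_{n\to\infty}\frac1n\ln\prod_{k=1}^n\frac{a(s\theta+(k-1)\alpha)}{\bar a\,|V(s\theta+k\alpha)|}.\tag{3}$$

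**Theorem 3.** *For every irrational $\alpha$ and admissible $\theta$, the operator (1)–(2) has localization if $L>\Delta_c$, and purely singular continuous spectrum if $L<\Delta_c$. In the first case every eigenfunction satisfies*
$$\limsup_{|n|\to\infty}\frac{\ln|\phi(n)|}{|n|}\le-(L-\Delta_c),$$
*with equality if $c$ has no real zero.*

Close approaches of the orbit to real zeros of $c$ are the *anti-resonances* of [HJY]. Suppose $c$ has real zeros, let $q_n$ be the continued fraction denominators of $\alpha$, and put
$$\tilde\delta=\limsup_{n\to\infty}\frac1{q_n}\Big(\ln q_{n+1}+\sum_{c(\theta')=0}\ln\|q_n(\theta-\theta')\|\Big),$$
counting zeros with multiplicity. Han and Jitomirskaya [HJ] proved that the transition is at $L=\beta$ for almost every phase, and that the spectrum is singular continuous whenever $L<\tilde\delta$. Han, Jitomirskaya and Yang [HJY] conjectured that the threshold is $\tilde\delta+\delta$.

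**Corollary 4.** *The conjecture of [HJY] holds for every admissible phase with $\delta=0$. In general both its pure point half and its singular continuous half are false.*

The obstruction to eigenvalues holds far beyond these two models.

**Theorem 5.** *In (1), let $v$ be any even real-analytic function on $\mathbb T$, and let $c\not\equiv0$ be analytic with $a(-x)=a(x-\alpha)$. Let $\theta$ be admissible, and define $\Delta_c$ by (3), with the same $V$. If $E$ is an eigenvalue, its Lyapunov exponent satisfies $L(E)\ge\Delta_c$.*

*If moreover $c$ has no real zero and the eigenfunction is $O(e^{-\gamma|n|})$ with $\gamma>0$, then $L(E)-\gamma\ge\Delta_c$.*

We make no claim at the threshold itself, where both spectral types are known to occur [AJZ].

### Method

The product in (3) is the leading, "forward scattering", term of Anderson's locator expansion [An]. To prove localization, we multiply a generalized eigenfunction by this product and regard the result as an atomic measure on $\mathbb T$. Its Cauchy transform solves an exact functional equation, and the boundary values of the transform reproduce the eigenfunction in a form that visibly decays. No finite-volume Green's function estimates are needed.

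Theorem 5 starts from the Wronskian comparison of Jitomirskaya and Simon [JS]. It also uses second-order estimates in a basis adapted to the eigenfunction, an idea that appears for completely resonant phases in [L3]. The new ingredient is a weighted matrix norm in which the gains from arbitrarily many resonances multiply.

## 2. Notation and quoted facts

We use the setting of Theorem 5, which includes (2). Let $b$ be the analytic continuation of $a^2$, so that $b(-z)=b(z-\alpha)$. For (2), $b(z)=c(z)c(-z-\alpha)$. After conjugating by a diagonal unitary, we may replace $c$ by $a$ in (1) and consider only real solutions.

Fix an admissible $\theta$ and put $x_n^s=s\theta+n\alpha$ for $s=\pm1$, $n\in\mathbb Z$. These points are pairwise distinct in $\mathbb T$. They form a set $\mathcal O=-\mathcal O$ on which $a>0$.

A solution $\phi\not\equiv0$ of $H\phi=E\phi$ defines an even function on $\mathcal O$ by $f(x_n^s)=\phi(sn)$. It satisfies
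$$a(x)f(x+\alpha)+a(x-\alpha)f(x-\alpha)+(v(x)-E)f(x)=0,\qquad x\in\mathcal O.\tag{4}$$
In particular, $f(x)$ and $f(x+\alpha)$ never both vanish.

Let $d(x)=\min(\|x-\theta\|,\|x+\theta\|)$. We will use the following separation property.

**(S)** Given $T$, every sufficiently small $R\in(0,\|2\theta\|/2)$ has this property: if $d(x)\le R$, $d(x+j\alpha)\le R$ and $j\neq0$, then $|j|\ge T$.

Indeed, $j\alpha$ is then within $2R$ of the set $\{0,\pm2\theta\}$, to which it does not belong.

Define
$$D(z)=\begin{pmatrix}E-v(z)&-b(z-\alpha)\\1&0\end{pmatrix},\qquad D_\ell(z)=D(z+(\ell-1)\alpha)\cdots D(z),$$
and $\Lambda=\lim_\ell\ell^{-1}\int_{\mathbb T}\ln\|D_\ell\|$. The Lyapunov exponent is $L(E)=\Lambda-\ln\bar a$.

We quote five facts.

**(F1)** The spectral measures of $H$ are carried by the energies that have a nonzero solution with $|\phi(n)|\le C(1+|n|)$ (Schnol's theorem, [Be]).

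**(F2)** For (2), $L(E)=L>0$ on the spectrum [BJ, JM].

**(F3)** For each $\varepsilon>0$ there are $R_0,C_\varepsilon>0$ such that $\|D_\ell(z)\|\le C_\varepsilon e^{(\Lambda+\varepsilon)\ell}$ for all $\ell$ and $|\operatorname{Im}z|\le2R_0$. On $\mathbb T$ this is the uniform subadditive theorem [Fu], applied to $\max(\ln\|D_\ell\|,\ell\Lambda)$. Continuity of one long block extends it to a strip.

**(F4)** The operator (1)–(2) has no absolutely continuous spectrum. If $a>0$, this follows from (F2), the Ishii–Pastur theorem, and the phase independence of the absolutely continuous spectrum [LS, Re]. If $a$ has a zero, then $H$ is a trace class perturbation of a direct sum of finite matrices.

**(F5)** Let $q$ be a continued fraction denominator of $\alpha$. The sum of $\ln|2\sin\pi(x+k\alpha)|$ over $q$ consecutive values of $k$, with its smallest term omitted, is $O(\ln q)$ uniformly in $x$ ([AJ]; also [HJY, Lemma 3.1]).

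## 3. Localization

In this section $v$ and $c$ are given by (2).

**Proposition 6.** *Let $0<\gamma<L-\Delta_c$. Every solution with $|\phi(n)|\le C(1+|n|)$ satisfies $|\phi(n)|\le C'e^{-\gamma|n|}$.*

Assume $\phi\not\equiv0$. Put
$$\mu=\kappa V,\qquad \Gamma_n^s=\prod_{k=1}^n\frac{a(x^s_{k-1})}{\mu(x_k^s)},\qquad\Gamma_0^s=1.$$
The function $\mu$ is even and has simple zeros at $\pm\theta$. Fix $\gamma_1\in(\gamma,L-\Delta_c)$. By (3),
$$|\Gamma_n^s|\le Ae^{-\gamma_1n}.\tag{5}$$
This is the only quantitative arithmetic input to the proof.

### Step 1. A small denominator estimate

**Lemma 7.** *For $1\le n\le m$ and $s,t=\pm1$,*
$$\mathcal K^{s,t}(n,m):=\frac{|\mu(x_n^s)\,\Gamma_n^s\,\Gamma^t_{m-n}|}{\|x_m^s+t\theta\|}\le Ce^{-\gamma m},$$
*with $C$ independent of $n$ and $m$.*

*Proof.* Consider the $1$-periodic function
$$g(z)=\frac{\prod_{k=n}^{m-1}c(z+k\alpha)}{\prod_{k=n}^m\mu(z+k\alpha)}.$$
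It tends to $0$ as $\operatorname{Im}z\to\pm\infty$. Its poles are simple and lie at the points $-x_l^t$ with $n\le l\le m$, $t=\pm1$. Hence
$$g(z)=\sum_{l,t}g_{l,t}\cot\pi(z+x_l^t),\qquad g_{l,t}=\pi\operatorname{Res}_{-x_l^t}g .$$
Splitting the products at $k=l$ and using $a(-x)=a(x-\alpha)$ gives
$$|g_{l,t}|=C_0|\Gamma^t_{l-n}\Gamma^{-t}_{m-l}|,\qquad C_0=\pi/|\mu'(\theta)|.$$
Also $|\mu(x_n^s)\Gamma_n^s\,g(s\theta)|=|\Gamma_m^s|$.

Fix $s$ and $n$, and write $k(l,t)=e^{\gamma l}\mathcal K^{s,t}(n,l)$. Choose $T$ so that
$$8A\sum_{j\ge T}e^{-(\gamma_1-\gamma)j}\le\tfrac12,$$
and choose $R$ as in (S). Call $(l,t)$ *resonant* if $\|x_l^s+t\theta\|\le R$. For nonresonant pairs, (5) gives $k(l,t)\le C/R$.

Suppose $(m,t)$ is resonant. Evaluate the partial fraction expansion at $z=s\theta$ and solve for the term $(m,t)$. The quantity $\|y\|\,|\cot\pi y|$ is always at most $1$, and is at least $1/4$ when $\|y\|\le1/4$. Therefore
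$$\tfrac14k(m,t)\le \frac A{C_0}+A\sum_{\substack{n\le l\le m,\ t'=\pm1\\(l,t')\ne(m,t)}}k(l,t')\,e^{-(\gamma_1-\gamma)(m-l)}.$$
By (S), every resonant pair in this sum has $l\le m-T$. Thus
$$k(m,t)\le C'+\tfrac12\max_{n\le l<m,\ t'}k(l,t'),$$
where $C'$ is independent of $n$ and $m$, and an empty maximum is $0$. Induction on $m$ finishes the proof. ∎

### Step 2. A functional equation

By (5),
$$\nu^s=\sum_{j\ge0}f(x_j^s)\,\Gamma_j^s\,\delta_{x_j^s},\qquad s=\pm1,$$
are finite real measures on $\mathbb T$. They are nonzero and mutually singular. Let $S_s=\nu^s(\mathbb T)$.

For any real pair $\omega=(\omega_+,\omega_-)$ with
$$\omega_+S_++\omega_-S_-=0,\tag{6}$$
put $\nu=\omega_+\nu^++\omega_-\nu^-$. For $z\notin\mathbb R$ define
$$\chi(z)=\int\cot\pi(z+x)\,d\nu(x),$$
$$F(z)=b(z)\chi(z+\alpha)+\mu(z)\mu(z-\alpha)\chi(z-\alpha)+(v(z)-E)\mu(z)\chi(z).$$

**Lemma 8.** *$F$ is a real constant, depending linearly on $\omega$.*

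*Proof.* If $p$ is a trigonometric polynomial, then $(p(z)-p(-x))\cot\pi(z+x)$ is a trigonometric polynomial in $z$, with degree and coefficients bounded uniformly in real $x$. So, at the cost of adding a trigonometric polynomial to $F$, we may evaluate the coefficient of each cotangent at its pole.

Fix $s$ and drop it from the notation. Put $\nu_j=f(x_j)\Gamma_j$ for $j\ge0$, and $\nu_j=0$ for $j<0$. The resulting coefficient of $\cot\pi(z+x_j)$ is $\omega_s$ times
$$b(x_{j-1})\nu_{j-1}+\mu(x_j)\mu(x_{j+1})\nu_{j+1}+(v(x_j)-E)\mu(x_j)\nu_j .$$
For $j\le0$ this vanishes because $\mu(x_0)=0$. For $j\ge1$ it equals $\mu(x_j)\Gamma_j$ times the left side of (4) at $x_j$, so it vanishes again. Hence $F$ is a trigonometric polynomial.

Let $w=e^{2\pi iz}$ and $Q=e^{2\pi i\alpha}$. Since $\nu$ is real and has total mass zero, for $\operatorname{Im}z>0$ we have
$$\chi(z)=\sum_{k\ge1}\chi_kw^k,\qquad \chi(-z)=\sum_{k\ge1}\overline{\chi_k}\,w^k,\qquad \chi_k=-2i\int e^{2\pi ikx}d\nu(x).\tag{7}$$
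As $w\to0$,
$$b=\lambda_1\lambda_3Q^{-1}w^{-2}+O(w^{-1}),\qquad\mu=-\kappa w^{-1}+O(1),\qquad v=w^{-1}+O(1).$$
Note that $\kappa^2+\lambda_1\lambda_3=\kappa$. If $\chi_kw^k$ is the first nonzero term of $\chi$, it follows that
$$F(z)=\chi_k\,(1-Q^{1-k})(\lambda_1\lambda_3Q^{k-1}-\kappa^2)\,w^{k-2}+O(w^{k-1}).\tag{8}$$
The displayed coefficient vanishes for $k=1$. So in every case $F$ is bounded as $\operatorname{Im}z\to+\infty$. Since $F(\bar z)=\overline{F(z)}$, it is a real constant. ∎

### Step 3. Boundary values

For real $x$ and $0<|y|\le1$ we have $|\cot\pi(x+iy)|\le C/\max(\|x\|,|y|)$. By dominated convergence,
$$|y\chi(x+iy)|\le C,\qquad \lim_{y\to0}iy\,\chi(x+iy)=\nu(\{-x\})/\pi.\tag{9}$$

Fix $s$, write $x_n=x_n^s$ and $z_n=x_n+iy$, and put
$$\Gamma_n(y)=\prod_{k=1}^n\frac{a(x_{k-1})}{\mu(z_k)}.$$
Since $|\sin(x+iy)|\ge|\sin x|$, we have $|\Gamma_n(y)|\le|\Gamma_n^s|$. Define $u_y=u_y^s$ by
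$$u_y(n)=\Gamma_n(y)\mu(z_n)\chi(z_n)\quad(n\ge0),\qquad u_y(-1)=\frac{\mu(z_0)\mu(z_{-1})\chi(z_{-1})}{a(x_{-1})}.$$

For $n\ge1$ we have $u_y(n)=a(x_{n-1})\Gamma_{n-1}(y)\chi(z_n)$. Lemma 7 therefore gives, uniformly in $y$,
$$|u_y(n)|\le C\sum_{t=\pm1}\sum_{m\ge n}(1+m-n)\,\mathcal K^{s,t}(n,m)\le Ce^{-\gamma n}.\tag{10}$$
The same majorant shows that $u_0(n)=\lim_{y\to0}u_y(n)$ exists for $n\ge1$.

For $n=0$ and $n=-1$, apply (9) to the atoms at $x_0^{-s}$ and $x_1^{-s}$, noting that $\Gamma_1^{-s}=a(x_{-1})/\mu(x_{-1})$. The limits exist and equal
$$u_0(0)=k_sf(x_0),\qquad u_0(-1)=k_sf(x_{-1}),\qquad k_s:=\omega_{-s}\,\mu'(s\theta)/\pi.\tag{11}$$

By the definition of $F$, for $n\ge0$,
$$a(x_n)u_y(n+1)+a(x_{n-1})u_y(n-1)+(v(x_n)-E)u_y(n)=F\,\Gamma_n(y)+e_y(n),\tag{12}$$
where
$$e_y(n)=(b(x_n)-b(z_n))\Gamma_n(y)\chi(z_{n+1})+(v(x_n)-v(z_n))u_y(n).$$
The factorization $b(z)=c(z)c(-z-\alpha)$ gives $|b(x+iy)-b(x)|\le C(|y|a(x)+y^2)$. Hence
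$$|e_y(n)|\le C|y|\Big(|u_y(n)|+|u_y(n+1)|+|\Gamma_n^s|\,|y\chi(z_{n+1})|\Big)\le C'|y|e^{-\gamma n}.\tag{13}$$

Multiply (12) by $f(x_n)$, sum over $n\ge N\ge0$, and use (4). This gives
$$W_y^s(N):=a(x_{N-1})\big[f(x_N)u_y(N-1)-f(x_{N-1})u_y(N)\big]=\sum_{n\ge N}f(x_n)\big(F\,\Gamma_n(y)+e_y(n)\big).\tag{14}$$
Take $N=0$ and let $y\to0$. The left side tends to $0$ by (11). Thus $FS_s=0$ for both signs $s$.

We can now choose $\omega\ne0$ satisfying (6) for which $F=0$. If $(S_+,S_-)\ne0$, any nonzero solution of (6) works. If $S_+=S_-=0$, condition (6) is empty, and the linear functional $\omega\mapsto F$ on $\mathbb R^2$ has a nonzero kernel. Fix such an $\omega$.

By (12) and (13), $u_0$ solves the same recurrence as $f(x_n)$. Its initial data are (11). So $u_0(n)=k_s\phi(sn)$, and (10) gives
$$|k_s\,\phi(sn)|\le Ce^{-\gamma n},\qquad n\ge1,\quad s=\pm1.\tag{15}$$

It remains to show that $k_+$ and $k_-$ are nonzero. For this we record that, for fixed $N$,
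$$W_y^s(N)=O(y),\qquad\text{and}\qquad W_y^s(N)=o(y)\ \text{ if }k_s=0.\tag{16}$$
The first bound follows from (13) and (14). If $k_s=0$, then $u_y(n)\to0$ for each $n$. Also $y\chi(z_{n+1})\to0$ for $n\ge0$ by (9), because $-x_{n+1}^s=x^{-s}_{-n-1}$ is not an atom of $\nu$. Dominated convergence in (13)–(14) gives the second bound.

### Step 4. Nondegeneracy

The measure $\nu$ is real, nonzero and of mass zero, so some $\chi_k$ is nonzero. Since $\alpha$ is irrational and $\kappa^2>\lambda_1\lambda_3$, formula (8) with $F=0$ forces $\chi_1\ne0$.

On the upper half-plane put
$$\Omega(z)=\mu(z)\mu(z-\alpha)\chi(z-\alpha)\chi(-z)-b(z-\alpha)\chi(z)\chi(\alpha-z).$$
Direct substitution gives
$$\Omega(z)-\Omega(z+\alpha)=F(z)\chi(-z)-F(-z)\chi(z)=0.$$
So $\Omega$ has periods $1$ and $\alpha$, and is constant. Letting $w\to0$ and using (7),
$$\Omega=(\kappa^2-\lambda_1\lambda_3)|\chi_1|^2\neq0 .$$

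Take $z=\theta+iy$ with $y\downarrow0$, and let $a_*=a(\theta-\alpha)=a(-\theta)$. Set
$$\mathbf p=(\phi(0),\phi(-1)),\qquad \mathbf u=(u_y^+(0),u_y^+(-1)),\qquad \tilde{\mathbf u}=(u^-_{-y}(0),u^-_{-y}(1)).$$
Then $\mathbf p\neq0$, $\mathbf u\to k_+\mathbf p$ and $\tilde{\mathbf u}\to k_-\mathbf p$. Moreover
$$a_*\det(\mathbf p,\mathbf u)=W_y^+(0),\qquad a_*\det(\mathbf p,\tilde{\mathbf u})=-W^-_{-y}(1).$$
The definitions give
$$\mu(z)\Omega=a_*u_y^+(-1)u^-_{-y}(0)-\frac{b(z-\alpha)}{a_*}u_y^+(0)u_{-y}^-(1)=-a_*\det(\mathbf u,\tilde{\mathbf u})+O(y|\mathbf u||\tilde{\mathbf u}|).$$
Now use the identity $\det(\mathbf u,\tilde{\mathbf u})\,\mathbf p=\det(\mathbf p,\tilde{\mathbf u})\,\mathbf u-\det(\mathbf p,\mathbf u)\,\tilde{\mathbf u}$. Since $|\mu(z)|$ is comparable to $y$ and $\Omega\ne0$,
$$y\le C\Big(|\mathbf u|\,|W^-_{-y}(1)|+|\tilde{\mathbf u}|\,|W_y^+(0)|+y\,|\mathbf u||\tilde{\mathbf u}|\Big).$$
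If $k_+=0$ or $k_-=0$, the right side is $o(y)$ by (16), which is impossible. So both are nonzero, and (15) proves Proposition 6. ∎

## 4. Absence of eigenvalues: proof of Theorem 5

Let $\phi\in\ell^2$ be an eigenfunction. We prove both assertions together, setting $\gamma=0$ for the first. Since $\phi(-n)$ is an eigenfunction at phase $-\theta$, it suffices to bound the term $s=+1$ in (3).

### Step 1. Adapted bases

For $x\in\mathcal O$ let $\Phi(x)=(a(x-\alpha)f(x),\,f(x-\alpha))^T\neq0$. Equation (4) reads
$$D(x)\Phi(x)=a(x-\alpha)\Phi(x+\alpha).\tag{17}$$
Choose $U_t\in SL_2(\mathbb R)$ with first column $\Phi(t\theta)$, for $t=\pm1$.

**Lemma 9.** *There are numbers $\rho_\ell\to0$ such that, for $|j|=\ell$ and $s,t=\pm1$, the vector $U_t^{-1}\Phi(x_j^s)=(\xi_1,\xi_2)^T$ satisfies*
$$|\xi_1|\le\rho_\ell,\qquad|\xi_2|\le\rho_\ell\,\|x_j^s-t\theta\|.$$
*If $\gamma>0$, one can take $\rho_\ell=C(1+\ell)e^{-\gamma\ell}$.*

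*Proof.* Let $W(x,x')=\det(\Phi(x),\Phi(x'))$ and $G(x)=|f(x)|+|f(x-\alpha)|$. By (4), the difference $W(x+\alpha,x'+\alpha)-W(x,x')$ equals
$$(v(x')-v(x))f(x)f(x')+\big(a(x'-\alpha)-a(x-\alpha)\big)\big(f(x-\alpha)f(x')+f(x)f(x'-\alpha)\big).$$
The functions $v$ and $a$ are Lipschitz, and $\phi$ tends to zero at infinity. Telescoping gives
$$|\xi_2|=|W(t\theta,x_j^s)|\le C\|x_j^s-t\theta\|\sum_{k\in\mathbb Z}G(x_k^t)G(x^s_{k+j}).$$
Since $G(t\theta)>0$, the term $k=0$ of this sum bounds $|\xi_1|$ up to a constant. The sum is the inner product of one $\ell^2$ sequence with a translate of another, so it tends to $0$ as $|j|\to\infty$. If $\gamma>0$, it is $O((1+\ell)e^{-\gamma\ell})$. ∎

Write $\theta_k=\theta+k\alpha$ and $d_k=d(\theta_k)$. Then $d_0=0$, and $d_k>0$ for $k>0$.

Fix $\varepsilon>0$, take $R_0$ from (F3), and let $R\le R_0$ be small. Call $k\ge0$ *resonant* if $d_k\le R$. In that case let $s_k$ be the sign with $\|\theta_k-s_k\theta\|=d_k$. By (S), distinct resonant sites are at least $T$ apart, where $T\to\infty$ as $R\to0$. We take $R$ so small that $\rho_\ell\le1/2$ for $\ell\ge T$.

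For resonant sites $m<n$ define
$$M_{m,n}(\zeta)=U_{s_n}^{-1}D_{n-m}(\theta_m+\zeta)\,U_{s_m},\qquad \tau_{m,n}(\zeta)=\prod_{k=m}^{n-1}a(\theta_{k-1}+\zeta).$$
Here $\tau_{m,n}$ is defined for real $\zeta$, where $\det M_{m,n}=\tau_{m,n}^2$. If $k\in(m,n)$ is resonant, then $M_{m,n}=M_{k,n}M_{m,k}$.

For an analytic matrix function $M$ put
$$[M]_r=\sup_{|\zeta|\le2r}\max\Big(|M_{12}|,\ \frac{|M_{11}|}r,\ \frac{|M_{22}|}r,\ \frac{|M_{21}|}{r^2}\Big).$$
Multiplying out the entries gives
$$[MM']_r\le2r\,[M]_r[M']_r.\tag{18}$$

### Step 2. The radius can be decreased at bounded cost

**Lemma 10.** *Let $m<n$ be resonant, $\ell=n-m$, and $h=\max(d_m,d_n)\le r\le R_0$. Then*
$$[M_{m,n}]_h\le25\,[M_{m,n}]_r.$$
*Also, $\tau_{m,n}(\zeta_1)\le6\rho_\ell\, h\,[M_{m,n}]_r$ for some real $\zeta_1$ with $|\zeta_1|\le h$.*

*Proof.* Write $M=M_{m,n}$, $X=[M]_r$ and $\rho=\rho_\ell$. By Cauchy's estimates, on $|\zeta|\le r$,
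$$|M_{12}|,\ |M_{11}'|,\ |M_{22}'|\le X,\qquad |M_{21}''|\le2X.$$
Choose $\zeta_1,\zeta_2\in[-h,h]$ with $\theta_m+\zeta_1=s_m\theta$ and $\theta_n+\zeta_2=s_n\theta$ in $\mathbb T$. Put $\eta=|\zeta_1-\zeta_2|\le2h$ and $\tau_i=\tau_{m,n}(\zeta_i)$. Admissibility gives $\eta,\tau_1,\tau_2>0$.

By (17) and the formula for the inverse of a $2\times2$ matrix,
$$\binom{M_{11}}{M_{21}}(\zeta_1)=\tau_1U_{s_n}^{-1}\Phi(s_m\theta+\ell\alpha),\qquad \binom{M_{22}}{-M_{21}}(\zeta_2)=\tau_2U_{s_m}^{-1}\Phi(s_n\theta-\ell\alpha).$$
Lemma 9 therefore gives
$$|M_{11}(\zeta_1)|\le\rho\tau_1,\qquad |M_{22}(\zeta_2)|\le\rho\tau_2,\qquad |M_{21}(\zeta_i)|\le\rho\eta\tau_i .$$
Consequently
$$\tau_1^2=\det M(\zeta_1)\le\rho\tau_1(\rho\tau_2+X\eta)+X\rho\eta\tau_1,$$
so $\tau_1\le\rho^2\tau_2+2\rho X\eta$. The same inequality holds with the indices exchanged. As $\rho\le1/2$, we obtain
$$\tau_1,\tau_2\le3\rho X\eta,$$
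which proves the second assertion. It also shows that $|M_{11}(\zeta_1)|$ and $|M_{22}(\zeta_2)|$ are at most $X\eta$, and that $|M_{21}(\zeta_i)|\le X\eta^2$.

If $h>r/2$, then $[M]_h\le4X$ trivially. Otherwise let $|\zeta|\le2h\le r$. The derivative bounds give $|M_{11}(\zeta)|,|M_{22}(\zeta)|\le5hX$. Newton interpolation at $\zeta_1,\zeta_2$ gives
$$|M_{21}(\zeta)|\le X\eta^2+2X\eta\cdot3h+X(3h)^2\le25h^2X.\qquad∎$$

### Step 3. The gains multiply

Call a pair of resonant sites $m<n$ a *valley* if $h=\max(d_m,d_n)\le d_k$ for all $m<k<n$. For a valley put $Y_{m,n}=50\,[M_{m,n}]_h$. Let $\prod^*$ denote a product over resonant sites only. We claim that, for small $R$,
$$Y_{m,n}\le e^{(\Lambda+2\varepsilon)(n-m)}{\prod_{m<k<n}}^{\!\!*}\ d_k.\tag{19}$$

We use induction on the number of resonant sites strictly between $m$ and $n$. If there are none, Lemma 10 with $r=R_0$ and (F3) give $Y_{m,n}\le C_\varepsilon'e^{(\Lambda+\varepsilon)(n-m)}$. The constant does not depend on $R$, and $n-m\ge T$. So (19) holds once $R$ is small.

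Otherwise let $k$ minimize $d_k$ over $m<k<n$. Then $(m,k)$ and $(k,n)$ are valleys, and for each of them the number $h$ equals $d_k$. Lemma 10 with $r=d_k$ and (18) give
$$Y_{m,n}\le d_k\,Y_{m,k}\,Y_{k,n}.$$
This proves (19).

Next, $\tau_{m,n}(0)^2=\det M_{m,n}(0)\le2h^2[M_{m,n}]_h^2$, so $\tau_{m,n}(0)\le hY_{m,n}$.

If $a>0$ and $\gamma>0$, then $\ln a$ is Lipschitz, and the second assertion of Lemma 10 with $r=h$ improves this bound. For small $R$,
$$\tau_{m,n}(0)\le e^{CR\ell}\tau_{m,n}(\zeta_1)\le e^{CR\ell}\rho_\ell\,hY_{m,n}\le e^{(\varepsilon-\gamma)\ell}\,hY_{m,n}.$$
In both cases, every valley with $d_m\le d_n$ satisfies
$$\tau_{m,n}(0)\le e^{(\Lambda-\gamma+3\varepsilon)(n-m)}{\prod_{m<k\le n}}^{\!\!*}\ d_k.\tag{20}$$

Given a resonant $n>0$, let $m$ be the largest integer in $[0,n)$ with $d_m\le d_n$. It exists because $d_0=0$, and $(m,n)$ is a valley. Repeat this until $0$ is reached, and multiply the inequalities (20). Resonant sites have bounded gaps, $a$ is bounded, and $a(\theta_{-1})>0$. So for all $n\ge1$,
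$$\prod_{k=1}^na(\theta_{k-1})\le Ce^{(\Lambda-\gamma+3\varepsilon)n}{\prod_{1\le k\le n}}^{\!\!*}\ d_k.\tag{21}$$

Finally, $V_R(x)=|V(x)|\max(1,R/d(x))$ extends to a positive continuous function, and $\int\ln V_R\ge\int\ln|V|=0$. By unique ergodicity,
$$\prod_{k=1}^n|V(\theta_k)|=\prod_{k=1}^nV_R(\theta_k)\min(1,d_k/R)\ge C^{-1}e^{-\varepsilon n}{\prod_{1\le k\le n}}^{\!\!*}\ d_k.$$
Dividing (21) by this gives $\Delta_c\le\Lambda-\ln\bar a-\gamma+4\varepsilon$. Letting $\varepsilon\to0$ proves Theorem 5. ∎

### Proofs of Theorems 3 and 1

If $L>\Delta_c$, Proposition 6 and (F1) show that the spectral measures are carried by eigenvalues, and that eigenfunctions decay at least at the stated rate. When $a>0$, Theorem 5 and (F2) exclude faster decay. If $L<\Delta_c$, they exclude eigenvalues, and (F4) leaves only singular continuous spectrum. This proves Theorem 3.

For $2\theta\notin\alpha\mathbb Z+\mathbb Z$, Theorem 1 is the case $\lambda_1=\lambda_3=0$, $\lambda_2=1/\lambda$, in which $L=\ln\lambda$ and $\Delta_c=\Delta$. For the remaining phases we show in §5.1 that $\Delta=2\beta$. There Liu proved localization for $\ln\lambda>2\beta$ [L1] and singular continuous spectrum for $0<\ln\lambda<2\beta$ [L3]. ∎

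## 5. Arithmetic of the threshold

Put $\Sigma_n(x)=-\sum_{k=1}^n\ln|2\sin\pi(x+k\alpha)|$. Then
$$\Delta=\max_\pm\ \limsup_{n\to\infty}\frac{\Sigma_n(0)+\Sigma_n(\pm2\theta)}n.$$

Apply unique ergodicity to a continuous minorant of $-\ln|2\sin\pi x|$ with integral at least $-\varepsilon/2$. It shows that, for any $Z\subset[1,n]$, the terms of $\Sigma_n(x)$ with $k\notin Z$ sum to at least $-\varepsilon n-C_\varepsilon(1+|Z|)$. In particular, uniformly in $x$,
$$\Sigma_n(x)\ge\sum_{k\in Z}\ln\frac1{\|x+k\alpha\|}-o(n)\qquad\text{if }|Z|=o(n).\tag{22}$$

Let $q\le n<q'$ be consecutive continued fraction denominators. Call $k$ *close* if $\|x+k\alpha\|<1/(4q)$. Since $\|j\alpha\|>1/(2q)$ for $0<|j|<q$, any $q$ consecutive integers contain at most one close index.

By (F5), the terms that are not close in a full block of length $q$ sum to $O(\ln q)$. If we complete the last block, the added terms that are not close sum to at least $-o(q)$, by the estimate preceding (22). Hence
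$$\Sigma_n(x)\le\sum_{\text{close }k\in[1,n]}\ln\frac1{\|x+k\alpha\|}+o(n).\tag{23}$$

### 5.1. The bounds in Theorem 2

Write $n=Jq+r$ with $0\le r<q$, and put $B=\ln(q'/n)$. Then $0<B\le\beta q+o(q)$.

The points $x+k\alpha$, $0\le k\le n$, are $1/(2q')$-separated, and at most $J+1$ of these indices are close. After the point nearest to $0$, the $i$-th nearest is at distance at least $i/(4q')$ from $0$. So the close indices other than the nearest contribute at most
$$\ln\frac{(4q')^J}{J!}\le JB+o(n)$$
to (23). For $x=0$ the nearest index is $k=0$, which is not in the sum. Thus
$$\Sigma_n(0)\le JB+o(n).\tag{24}$$

Suppose first that $2\theta=k_0\alpha$ in $\mathbb T$. With the singular term omitted, $\Sigma_n(\pm2\theta)=\Sigma_{n\pm k_0}(0)+O(1)$. Then (24), together with (22) at $n=q+|k_0|$, gives $\Delta=2\beta$. Here $\delta=\beta$ and $\Delta^*(\beta,\beta)=2\beta$, so the bounds hold.

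Now let $2\theta\notin\alpha\mathbb Z+\mathbb Z$. Taking $Z=\{n\}$ in (22) gives $\Delta\ge\max(\beta,\delta)$.

For the upper bound we may assume $\delta<\infty$, and by symmetry we consider only the sign $+$. Put
$$P=\max_{1\le k\le n}\ln\frac1{\|2\theta+k\alpha\|}\le\delta n+o(n).$$
We have two estimates:
$$\Sigma_n(2\theta)\le P+JB+o(n),\qquad \Sigma_n(2\theta)\le\delta r+JP+o(n).\tag{25}$$
The first follows from the separation argument above. The second follows from (23) by splitting $[1,n]$ into $[1,r]$ and $J$ blocks of length $q$.

Reduce the index attaining $P$ modulo $q$ to an integer $k_0$ with $|k_0|\le q/2$. Then $\|2\theta+k_0\alpha\|\le e^{-P}+e^{-B}$, so
$$\min(P,B)\le\delta q/2+o(q).\tag{26}$$

If $B\le P$, then (24)–(26) give
$$\Sigma_n(0)+\Sigma_n(2\theta)\le P+2JB+o(n)\le\big(\delta+\min(\delta,2\beta)\big)n+o(n).$$
If $P<B$, they give
$$\Sigma_n(0)+\Sigma_n(2\theta)\le(\beta+\delta/2)Jq+\delta r+o(n).$$
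Both bounds are at most $\Delta^*n+o(n)$. Hence $\Delta\le\Delta^*$.

### 5.2. The upper bound is attained

Fix $\alpha$ with $0<\beta<\infty$, fix $\delta\in(0,\infty)$, and put $\sigma=\min(\beta,\delta/2)$. Let $\xi_k=c_0e^{-\delta|k|}$, where $c_0\le1/4$ is so small that
$$\sum_{|k|>K}2\xi_k\le\tfrac18e^{-\delta K}\qquad\text{for all }K\ge0.$$
Define the interval
$$I(K)=-K\alpha+\big[\tfrac14e^{-\delta K},\tfrac12e^{-\delta K}\big]\subset\mathbb T.$$
Call $K$ *good* if $\|x+k\alpha\|\ge\xi_k$ for all $x\in I(K)$ and $|k|\le K$. The integer $0$ is good.

**Claim.** Let $K_0$ be good and $0<\varepsilon<1/10$. Let $q\to\infty$ along denominators with $(\ln q')/q\to\beta$, and put $J=\lfloor q'e^{-(1-3\varepsilon)\sigma q}\rfloor$. For large $q$ there is a good integer
$$K\in[(J+\tfrac12)q,\ (J+\tfrac12+\varepsilon)q]$$
with $I(K)\subset I(K_0)$.

*Proof.* Let $\eta=\|q\alpha\|$. Then $J\to\infty$, and $J\eta$ is comparable to $e^{-(1-3\varepsilon)\sigma q}$. Let $l=|I(K_0)|$, and choose $N>K_0$ with $\sum_{|k|>N}8\xi_k<\varepsilon l/10$. The open set
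$$\mathcal U=\{x\in\operatorname{int}I(K_0):\ \|x+k\alpha\|>\xi_k\text{ for }K_0<|k|\le N\}$$
has measure at least $l/2$. It contains a finite union $\mathcal V$ of closed intervals of measure at least $l/3$.

By uniform equidistribution, at least $\varepsilon ql/4$ integers $K$ in the stated range satisfy $-K\alpha\in\mathcal V$. For large $q$ these satisfy $I(K)\subset\mathcal U$.

The points $K\alpha$, for $K$ in this range, are $1/(2q)$-separated. So the number of $K$ with $\|(K-k)\alpha\|<2\xi_k$ for some $N<|k|\le\sqrt q$ is at most
$$\sum_{N<|k|\le\sqrt q}(8q\xi_k+1)\le\varepsilon ql/10+2\sqrt q.$$
Choose $K$ outside this exceptional set with $-K\alpha\in\mathcal V$.

For large $q$, the inequality $\|(K-k)\alpha\|\ge2\xi_k$ also holds when $\sqrt q<|k|\le K$ and $k\ne K$. There are three cases.

- If $k\not\equiv K\pmod q$, the left side is at least $1/(2q)-(2J+2)\eta\ge1/(4q)$.
- If $K-k=jq$ with $j\ge J/2$, the left side is $j\eta\ge C^{-1}e^{-(1-3\varepsilon)\delta q/2}$, while $|k|\ge(1-2\varepsilon)q/2$.
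- If $K-k=jq$ with $1\le j<J/2$, the left side is at least $\eta\ge e^{-(\beta+1)q}$, while $k>Jq/2$.

Finally, $2K<q'$, so $\|(K-k)\alpha\|\ge\eta\ge e^{-\delta K}$ for all $|k|\le K$ with $k\neq K$. For $x\in I(K)$ and $N<|k|\le K$, $k\ne K$, it follows that
$$\|x+k\alpha\|\ge\tfrac12\|(K-k)\alpha\|\ge\xi_k .$$
The cases $|k|\le N$ and $k=K$ hold by construction. ∎

Iterate the claim with $\varepsilon\to0$ and $q\to\infty$, and let $2\theta$ be the common point of the nested intervals. Then $\|2\theta+k\alpha\|\ge\xi_k$ for all $k$, and $\|2\theta+K\alpha\|\le e^{-\delta K}$ along the sequence. So the phase exponent is exactly $\delta$.

For $1\le j\le J$, both $\|jq\alpha\|$ and $\|2\theta+(K-jq)\alpha\|$ are at most $2J\eta=e^{-(\sigma-o(1))q}$. Also $K-Jq\in[1,q]$. By (22),
$$\Sigma_K(0)+\Sigma_K(2\theta)\ge(\delta+2\sigma-o(1))K,\qquad \Sigma_q(0)+\Sigma_q(2\theta)\ge(\beta+\sigma-o(1))q.$$
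Hence $\Delta\ge\max(\delta+2\sigma,\beta+\sigma)=\Delta^*(\beta,\delta)$. This completes the proof of Theorem 2. ∎

### 5.3. Proof of Corollary 4

**The conjecture holds when $\delta=0$.** The singular continuous half is proved in [HJ]. By Theorem 3, it suffices to show that $\Delta_c\le\max(0,\tilde\delta)$. We use the notation of §5.1 and treat $s=+1$. The other sign is the same argument along the backward orbit.

By (25) and (26), $\Sigma_n(2\theta)\le o(n)$. This holds even if $\beta=\infty$.

The function $\ln(a(x)/\bar a)-\sum_{\theta'}\ln|2\sin\pi(x-\theta')|$ is continuous and has mean zero. Let $\tau=\min_{\theta'}\|q(\theta-\theta')\|$. Replacing $\alpha$ by its convergent with denominator $q$ shows that each of the $J$ full blocks in $[0,n)$ contains a $k$ for which $\theta+k\alpha$ is within $\tau+e^{-B}$ of the minimizing zero.

Apply (22) to each zero, with $Z=\emptyset$ for the other zero if there is one. Together with (24), this bounds the logarithm of the product in (3) by
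$$J\ln(\tau+e^{-B})+JB+o(n)\le J\ln(1+\tau q')+o(n).$$
If $c$ has a single simple zero, this gives $\Delta_c\le\max(0,\tilde\delta)$.

Otherwise $c$ has two zeros, counted with multiplicity, and their sum is $-\alpha$ in $\mathbb T$. Let $\tau^*$ be the larger of the two numbers $\|q(\theta-\theta')\|$. Then $\|q(2\theta+\alpha)\|\le2\tau^*$. So $\|2\theta+k\alpha\|\le2\tau^*+1/q'$ for some $|k|\le q+1$. Since $\delta=0$, we get $2\tau^*+1/q'\ge e^{-o(q)}$, and therefore
$$\tau q'\le e^{o(q)}(2\tau\tau^*q'+1).$$
Again $\Delta_c\le\max(0,\tilde\delta)$.

**Both halves fail in general.** Fix $(\alpha,\theta)$ with $2\theta\notin\alpha\mathbb Z+\mathbb Z$. Take $\lambda_1=\lambda_3\in(0,\frac12)$ and $\lambda_2=-2\lambda_1\cos2\pi x_0$ with $x_0\in(\frac14,\frac12)$. The zeros of $c$ are $-\alpha/2\pm x_0$.

For almost every $x_0$, the phase $\theta$ is admissible, $\tilde\delta=\beta$ by the Borel–Cantelli lemma, and $\Delta_c=\Delta$ by Birkhoff's theorem applied to each sine factor of $a$. These quantities do not depend on $\lambda_1$, while $L=\ln(\kappa/\lambda_1)$ takes every positive value. So the conjectured threshold is $\beta+\delta$, and the true threshold is $\Delta$.

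The phases constructed in §5.2 have $\Delta>\beta+\delta$ when $0<\beta<\delta$, and $\Delta<\beta+\delta$ when $0<\delta<\beta$. The first case refutes the pure point half of the conjecture, and the second refutes the singular continuous half. ∎

## References

[An] P. W. Anderson, Absence of diffusion in certain random lattices, *Phys. Rev.* 109 (1958).

[AJ] A. Avila, S. Jitomirskaya, The Ten Martini Problem, *Ann. of Math.* 170 (2009).

[AJZ] A. Avila, S. Jitomirskaya, Q. Zhou, Second phase transition line, *Math. Ann.* 370 (2018).

[AYZ] A. Avila, J. You, Q. Zhou, Sharp phase transitions for the almost Mathieu operator, *Duke Math. J.* 166 (2017).

[Be] Yu. M. Berezanskii, *Expansions in Eigenfunctions of Selfadjoint Operators*, AMS, 1968.

[BJ] J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, *J. Stat. Phys.* 108 (2002).

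[Fu] A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).

[Go] A. Gordon, The point spectrum of the one-dimensional Schrödinger operator, *Uspekhi Mat. Nauk* 31 (1976).

[HJ] R. Han, S. Jitomirskaya, Full measure reducibility and localization for quasiperiodic Jacobi operators: a topological criterion, *Adv. Math.* 319 (2017).

[HJY] R. Han, S. Jitomirskaya, F. Yang, Anti-resonances and sharp analysis of Maryland localization for all parameters, arXiv:2205.04021.

[HW] J. He, X. Wang, The sharp spectral transition for almost Mathieu operators via alternating resonances, arXiv:2608.26590.

[J1] S. Jitomirskaya, Almost everything about the almost Mathieu operator II, *Proc. XIth International Congress of Mathematical Physics*, Int. Press, 1995.

[J2] S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, *Ann. of Math.* 150 (1999).

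[JL1] S. Jitomirskaya, W. Liu, Universal hierarchical structure of quasiperiodic eigenfunctions, *Ann. of Math.* 187 (2018).

[JL2] S. Jitomirskaya, W. Liu, Universal reflective-hierarchical structure of quasiperiodic eigenfunctions and sharp spectral transition in phase, *J. Eur. Math. Soc.* 26 (2024).

[JM] S. Jitomirskaya, C. A. Marx, Analytic quasi-periodic cocycles with singularities and the Lyapunov exponent of extended Harper's model, *Comm. Math. Phys.* 316 (2012); erratum, 317 (2013).

[JS] S. Jitomirskaya, B. Simon, Operators with singular continuous spectrum III, *Comm. Math. Phys.* 165 (1994).

[LS] Y. Last, B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators, *Invent. Math.* 135 (1999).

[L1] W. Liu, Small denominators and large numerators of quasiperiodic Schrödinger operators, *Peking Math. J.* 8 (2025).

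[L2] W. Liu, Distributions of resonances of supercritical quasi-periodic operators, *Int. Math. Res. Not.* (2024).

[L3] W. Liu, A doubled Gordon threshold for palindromic quasiperiodic Schrödinger operators, arXiv:2607.24188.

[Re] C. Remling, The absolutely continuous spectrum of Jacobi matrices, *Ann. of Math.* 174 (2011).
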